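\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\smash{\overline{\mathbb{C}P}}^2}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\N}{\mathcal N}

\begin{document}
\parskip 2pt

\title{A note on the stabilization of exotically knotted spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $k$, the closed manifold $4\CP\cs 21\CPb$ contains infinitely many topologically isotopic $2$-spheres, no two of which are related by a diffeomorphism after $k$ internal stabilizations. An upper bound in terms of the complexity of h-cobordisms then gives pairs for which the number of stabilizations needed is exactly $k+1$.
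\end{abstract}

\maketitle

\section{Introduction}

Baykur and Sunukjian \cite{BS} proved that two homologous surfaces in a $4$-manifold\footnote{Manifolds are smooth and oriented. Surfaces are closed, connected, oriented and smoothly embedded unless we say otherwise.} become smoothly isotopic once enough $1$-handles are added to them. When the complements are simply-connected, each handle may be taken to be an (internal) \emph{stabilization}, that is, a connected sum with an unknotted torus. This is the counterpart for surfaces of Wall's stabilization theorem \cite{Wall3}. Call two surfaces \emph{equivalent} if a diffeomorphism of the ambient manifold carries one to the other, and call them an \emph{exotic pair} if they are topologically isotopic but not equivalent. One stabilization undoes the exotic pairs produced by rim surgery and its relatives \cite{BS}. This raises the question of whether one stabilization, or any fixed number of them, is always enough.

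In manifolds with boundary, Guth \cite{Guth} found disks in the $4$-ball that need arbitrarily many stabilizations, and Hayden, Kang and Mukherjee \cite{HKM} found spheres that need more than one. In closed manifolds, Auckly \cite{Auckly}, building on work of Baraglia \cite{Baraglia}, found surfaces that need arbitrarily many stabilizations to become \emph{isotopic}. The obstruction there is an invariant of a diffeomorphism taking one surface to the other, so it applies to surfaces that are equivalent from the outset. To our knowledge, it has remained open whether an exotic pair of orientable surfaces in a closed, simply-connected $4$-manifold can stay exotic after even one stabilization. We show that no fixed number suffices, already for spheres in the single manifold
$$Z=4\CP\cs 21\CPb.$$

\begin{theorem}\label{main1}
Let $\alpha\in H_2(Z)$ be a primitive, non-characteristic class with $\alpha^2\geq 2$, and put $k=\lfloor \alpha^2/2\rfloor$. Then $\alpha$ is represented by infinitely many topologically isotopic spheres with simply-connected complements, no two of which are equivalent after $k$ stabilizations. In fact, any sequence of diffeomorphisms, $1$-handle additions and $1$-handle removals joining two of these spheres passes through a surface of genus at least $k+1$.
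\end{theorem}

The spheres are sections of $S^2$-bundle summands of $Z$, which we call \emph{standard spheres} (see Definition \ref{standard}). Our second result bounds the number of stabilizations from above by counting the excess intersections in the middle level of an h-cobordism. This is the quantity that Morgan and Szab\'o \cite{MS} minimize to define complexity.

\begin{theorem}\label{main2}
Let $W$ be an h-cobordism between closed, simply-connected $4$-manifolds $X_0$ and $X_1$ with one $2$-handle and one $3$-handle, whose ascending and attaching spheres meet transversally in $2c+1$ points. For each $k\geq 1$, the standard spheres of square $2k$ associated to $X_0$ and $X_1$ can be placed in the middle level of $W$ so that they are smoothly isotopic after $c(k+1)$ stabilizations.
\end{theorem}

The two bounds agree when $c=1$, so the constant in Theorem \ref{main1} is attained. That theorem also restricts regular homotopies.

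\begin{corollary}\label{exact}
Each primitive, non-characteristic class of square $2k\geq 2$ in $H_2(Z)$ is represented by an exotic pair of spheres that are smoothly isotopic after $k+1$ stabilizations, but are not equivalent after $k$.
\end{corollary}

\begin{corollary}\label{double}
Let $\Sigma$ and $\Sigma'$ be two of the spheres in Theorem \ref{main1}. Every generic regular homotopy from $\Sigma$ to a sphere equivalent to $\Sigma'$ passes through an immersion with at least $2k$ double points.
\end{corollary}

The strategy has parallels in work of Schwartz \cite{Schwartz}. She builds the h-cobordism of a reflection from an immersed sphere, spending one tube on each double point, and then plays the resulting bound against a Seiberg-Witten obstruction attached to the reflection. Here the tubes are spent in the opposite direction, turning the excess intersections of an h-cobordism into handles on a sphere, and the obstruction again comes from a reflection.

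Several ideas are borrowed. Exotic spheres were obtained from exotic manifolds that dissolve by Auckly, Kim, Melvin and Ruberman \cite{AKMR}, and Gabai's light bulb theorem \cite{Gabai} was applied to external stabilization in \cite{AKMRS}. We use Ruberman's $1$-parameter invariants \cite{Ruberman} and the neck-stretching argument of Kronheimer and Mrowka \cite{KM}. Counting monopoles between metrics stretched along different surfaces is an idea of Konno \cite{Konno}, and is also the mechanism in \cite{Baraglia}. The new point is that a \emph{single} surface of large positive square supplies two such metrics, by way of the reflections in exceptional spheres. The count between them is an invariant of the diffeomorphism type of the pair, and it survives stabilization.

\section{Preliminaries}

Throughout, $X$ and $Y$ denote closed, simply-connected $4$-manifolds.

\begin{definition}\label{related}
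A \bit{$1$-handle} for a surface $\Sigma\subset Y$ is an embedded $D^2\times I$ that meets $\Sigma$ exactly in $D^2\times\partial I$ and leaves it in a normal direction. Adding the handle replaces $D^2\times\partial I$ by $\partial D^2\times I$, and we require the orientation to extend. A stabilization is a special case, and $\Sigma\cs gT^2$ denotes the result of $g$ stabilizations. Two pairs $(Y,\Sigma)$ and $(Y',\Sigma')$ are \bit{$k$-related} if they are joined by a finite sequence of orientation preserving diffeomorphisms of pairs, $1$-handle additions and $1$-handle removals, in which every surface has genus at most $k$.

To \bit{blow up} a pair, choose an orientation preserving embedding of the unit ball pair of $(\mathbb C^2,\mathbb C\times 0)$ in $(Y,\Sigma)$, blow up its center, and take the proper transform of $\Sigma$. As $\Sigma$ is connected, any two choices of $m$ disjoint such balls differ by a diffeomorphism of the pair that is isotopic to the identity. Since the balls may be chosen away from any given $1$-handle, $k$-related pairs have $k$-related blow-ups.
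\end{definition}

\begin{definition}\label{standard}
For $p\geq 0$, let $F_p$ be the $S^2$-bundle over $S^2$ that has a section of square $p$. The bundle together with this section is unique up to diffeomorphism. The \bit{standard sphere} $\Sigma_p(X)$ is the section, viewed in $X\cs F_p$, where the sum is formed in a small ball away from it. When $p=2k$ we take $F_p=\mathbb CP^1\times\mathbb CP^1$, with section the graph of $z\mapsto z^k$.
\end{definition}

\begin{remark}\label{facts}
A fiber meets $\Sigma_p(X)$ once, so the complement of $\Sigma_p(X)$ is simply-connected and its class is primitive. If $X$ is not spin, then this class is not characteristic and $X\cs F_p\cong X\cs\CP\cs\CPb$. Complex conjugation on $F_p$ reverses the orientation of the section, and can be isotoped away from the section to fix a ball pointwise. So the orientation of a standard sphere does not affect the diffeomorphism type of the pair.

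Finally, blow up $F_{2k+1}$ at a point of the section, and then blow down the proper transform of the fiber through that point. This shows that the blow-up of $\Sigma_{2k+1}(X)$ is $\Sigma_{2k}(X\cs\CPb)$.
\end{remark}

We say that two surfaces are \emph{dual} if they meet transversally in exactly one point.

\begin{remark}\label{bulb}
We use the following case of the light bulb theorem \cite[Theorem 9.7]{Gabai}. \emph{Let $G\subset Y$ be a sphere with trivial normal bundle and simply-connected complement. Two homologous surfaces of the same genus, both dual to $G$, are smoothly isotopic. If they coincide near $G$, the isotopy can be chosen to fix a neighborhood of $G$.} Gabai's hypotheses that the surfaces be homotopic and $G$-inessential hold because $Y$ and $Y-G$ are simply-connected.
\end{remark}

The next lemma is the Norman trick \cite{Norman}, with kinks added to control the homology class as in \cite{Schwartz}.

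\begin{lemma}\label{norman}
Let $A\subset Y$ be a sphere with trivial normal bundle and simply-connected complement. Every class $b$ with $[A]\cdot b=1$ is represented by an embedded sphere dual to $A$.
\end{lemma}

\begin{proof}
A meridian of $A$ is null-homotopic in $Y-A$, so some immersed sphere meets $A$ once, positively. Its class differs from $b$ by a class orthogonal to $[A]$. Such a class comes from $H_2(Y-A)$, and is spherical there by the Hurewicz theorem. Taking a connected sum, we obtain an immersed sphere in the class $b$ that meets $A$ once.

Add kinks until the signed count of its double points is zero. Now remove each double point by tubing one sheet along the other to a parallel copy of $A$. A double point of sign $\pm$ changes the class by $\mp[A]$, so the total change is zero. No intersections with $A$ are created.
\end{proof}

We turn to gauge theory. Spin$^c$ structures are identified with their first Chern classes.

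\begin{definition}\label{count}
Suppose that $b^+(Y)\geq 3$, and let $K\in H^2(Y)$ be characteristic with
$$K^2=2\chi(Y)+3\sigma(Y)-4,$$
so that the Seiberg-Witten moduli space has expected dimension $-1$. A parameter $x$, consisting of a metric and a self-dual perturbation, is \bit{empty} if the equations have no solution for it, reducible or not. For empty parameters $x$ and $y$, let $n_K(x,y)\in\mathbb Z_2$ count the solutions over a generic path from $x$ to $y$.

The space of parameters is contractible and the reducible wall has codimension at least $3$, so this count does not depend on the path \cite{Ruberman}. It satisfies $n_K(x,z)=n_K(x,y)+n_K(y,z)$, and it vanishes if $x$ and $y$ are joined by a path of empty parameters.
\end{definition}

\begin{remark}\label{gluing}
If a diffeomorphism $r$ of $Y$ preserves $K$, then $n_K(x,r_*x)$ is the mod $2$ families invariant of its mapping torus. We need the gluing formula of Baraglia and Konno \cite{BK} for families over a circle, which extends a computation in \cite{Ruberman}. \emph{Let $Y=X\cs M$ with $b^+(X)\geq 3$ and $b^+(M)=1$, and let $K=K_X+K_M$ with $K_X^2=2\chi(X)+3\sigma(X)$ and $K_M^2=\sigma(M)$. Suppose that $r$ is the identity on the summand $X$, preserves $K_M$, and exchanges the two components of the positive cone of $M$. Then}
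$$n_K(x,r_*x)=SW_X(K_X)\pmod 2.$$
\end{remark}

Call a surface $S\subset Y$ of genus $g$ \emph{$K$-violating} if $S\cdot S=0$ and
$$\delta(S)=(K\cdot S)^2-\max(0,2g-2)^2>0.$$
The following is the $1$-parameter case of the construction in \cite{Konno}. We include a proof.

\begin{lemma}\label{necks}
To each pair of $K$-violating surfaces one can assign $n_K(S,S')\in\mathbb Z_2$, naturally with respect to diffeomorphisms and independently of the orientations of the surfaces, so that
\begin{enumerate}[(i)]
\item $n_K(S,S'')=n_K(S,S')+n_K(S',S'')$,
\item $n_K(S,S')=0$ if $S$ and $S'$ are disjoint, and
\item $n_K(S,r(S))=n_K(x,r_*x)$ for any empty $x$ and any diffeomorphism $r$ preserving $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_-$ denote the negative part of the scalar curvature. By the Weitzenb\"ock formula, the curvature $F$ of the determinant line of an unperturbed solution satisfies $\int|F^+|^2\leq\frac18\int s_-^2$. Since $4\pi^2K^2=\int|F^+|^2-\int|F^-|^2$, this gives
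\begin{equation}\label{weitz}
\int_Y|F|^2\ \leq\ \frac14\int_Y s_-^2-4\pi^2K^2.
\end{equation}

A \emph{neck} for $S$ is a collar $S\times S^1\times I$ of the boundary of a trivialized tubular neighborhood of $S$, together with a metric on $S$ of constant curvature and area $1$. Fix disjoint necks for $K$-violating surfaces $S_1,\dots,S_m$, and let $Y'$ be their complement. Say that a metric is \emph{stretched} along these necks if on the $i^{th}$ neck it is the product of $S_i$, a circle of length $1$ and an interval of length $R_i$, where
\begin{equation}\label{stretch}
\sum_i R_i\,\delta(S_i)\ >\ \frac1{16\pi^2}\int_{Y'}s_-^2-K^2.
\end{equation}
The $i^{th}$ neck contributes at least $4\pi^2R_i(K\cdot S_i)^2$ to the left side of \eqref{weitz}, by the Cauchy-Schwarz inequality on each copy of $S_i$. It contributes exactly $4\pi^2R_i\max(0,2g_i-2)^2$ to the right side. So \eqref{stretch} contradicts \eqref{weitz}, and a stretched metric with zero perturbation is empty.

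Lengthening a neck does not change the right side of \eqref{stretch}, so stretched metrics exist. Any two metrics stretched along the same necks are joined by a path of such metrics: first lengthen the necks sufficiently, and then interpolate linearly.

Now let $N$ and $N'$ be disjoint necks, and take a metric that is a product on both. Making $N$ long gives a metric that is stretched along $N$ alone, and also along the pair $\{N,N'\}$. The same holds for $N'$. Hence every metric stretched along $N$ is joined by empty parameters to every metric stretched along $N'$.

Any two necks for the same surface $S$ are disjoint from a third one, lying very close to $S$. We may therefore define $n_K(S,S')=n_K(x,x')$, where $x$ and $x'$ are stretched along any necks for $S$ and $S'$. Property (i) is inherited from Definition \ref{count}, and (ii) holds since disjoint surfaces have disjoint necks. For (iii), note that $n_K(x,r_*x)$ does not depend on the empty parameter $x$, and that $r_*x$ is stretched along $r(S)$ if $x$ is stretched along $S$.
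\end{proof}

\begin{definition}\label{invariant}
Suppose that $b^+(Y)\geq 3$, and let $\Sigma\subset Y$ be a surface of square $2k>0$ and genus at most $k$. Blow up the pair $2k$ times to obtain $(\widehat Y,\Sigma^+)$, with exceptional classes $e_1,\dots,e_{2k}$.

Fix, once and for all, a diffeomorphism of the blown-up ball that is the identity near the boundary and negates the exceptional class. (Isotope complex conjugation in a collar.) Applying it in all $2k$ balls gives a diffeomorphism $\rho$ of $\widehat Y$, the product of the \bit{reflections} in the $e_i$. Put $\Sigma^-=\rho(\Sigma^+)$. Then
$$[\Sigma^\pm]=[\Sigma]\mp(e_1+\dots+e_{2k}),\qquad \Sigma^\pm\cdot\Sigma^\pm=0.$$

Let $K\in H^2(Y)$ be characteristic, with $K\cdot\Sigma=0$ and $K^2=2\chi(Y)+3\sigma(Y)-4$. The class $\widehat K=K+e_1+\dots+e_{2k}$ satisfies the condition of Definition \ref{count} on $\widehat Y$, and $\widehat K\cdot\Sigma^\pm=\pm2k$. Since the genus of $\Sigma$ is at most $k$, \emph{both} $\Sigma^+$ and $\Sigma^-$ are $\widehat K$-violating. Set
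$$I_\Sigma(K)=n_{\widehat K}(\Sigma^+,\Sigma^-)\in\mathbb Z_2,$$
and let $\N(\Sigma)$ be the number of such classes $K$ with $I_\Sigma(K)\neq0$. By Definition \ref{related}, neither $I_\Sigma$ nor $\N(\Sigma)$ depends on the balls used to blow up.
\end{definition}

\section{Results}

We first establish the properties of $\N$.

\begin{proposition}\label{prop}
For pairs as in Definition \ref{invariant}, the following hold.
\begin{enumerate}[(i)]
\item $\N(\Sigma)$ is finite.
\item Pairs that are $k$-related have the same value of $\N$.
\item If $b^+(X)\geq3$, then $\N(\Sigma_{2k}(X))$ is at least the number of characteristic classes $K_X$ with $K_X^2=2\chi(X)+3\sigma(X)$ and $SW_X(K_X)$ odd.
\item If $X$ has $\CP\cs\CPb$ as a connected summand, then $\N(\Sigma_{2k}(X))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The numbers $\widehat K^2$ and $\delta(\Sigma^\pm)$ are the same for all $K$ under consideration. So by \eqref{stretch}, one pair of stretched metrics serves for all $K$. Fix a path of metrics between them, and compute each count using perturbations of $L^2$-norm at most $1$. The Weitzenb\"ock formula bounds $\int|F^+|^2$ uniformly along the path, and hence bounds $\int|F|^2$, because $\widehat K^2$ is fixed. Thus the classes $\widehat K$ that admit a solution lie in a bounded subset of $H^2(\widehat Y;\mathbb R)$.

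\smallskip
(ii) Invariance under diffeomorphisms of pairs follows from naturality. Suppose that $\Sigma_1$ is obtained by adding a $1$-handle to $\Sigma$, and that $\Sigma_1$ has genus at most $k$. Blow up away from the handle, so that $\Sigma_1^+$ is obtained by adding the same handle to $\Sigma^+$.

The normal bundle of $\Sigma^+$ is trivial. Choose a nowhere zero normal field that points away from the handle over its two feet. A small push-off $S$ of $\Sigma^+$ along this field is disjoint from both $\Sigma^+$ and $\Sigma_1^+$, and so $\rho(S)$ is disjoint from both $\Sigma^-$ and $\Sigma_1^-$. All six surfaces are $\widehat K$-violating. By parts (i) and (ii) of Lemma \ref{necks},
$$n_{\widehat K}(\Sigma^+,\Sigma_1^+)=0=n_{\widehat K}(\Sigma^-,\Sigma_1^-).$$
Therefore $I_{\Sigma_1}(K)=I_\Sigma(K)$ for every $K$.

\smallskip
(iii) Let $\Sigma$ be the graph of $z\mapsto z^k$ in $F_{2k}$. Blow up at $2k$ real points $(z_i,z_i^k)$, using small multiples of the unit ball in the coordinates $(z-z_i,\,w-z^k)$. Call the resulting manifold $M$. Complex conjugation lifts to a diffeomorphism $\tau$ of $M$, which acts by $-1$ on $H_2(M)$ and preserves the set $\Sigma^+$.

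Choose a fixed point of $\tau$ away from $\Sigma^+$ and the blown-up balls. Isotope $\tau$ near this point to be the identity on a small ball, and form the sum with $X$ there. Then $r=\rho\tau$ extends by the identity to a diffeomorphism of $\widehat Y=X\cs M$, and as sets
$$r(\Sigma^+)=\rho(\Sigma^+)=\Sigma^-.$$

The map $r$ acts by $-1$ on $H_2(F_{2k})$ and fixes each $e_i$. So it exchanges the components of the positive cone of $M$, and it preserves the class $K_M=e_1+\dots+e_{2k}$, whose square is $-2k=\sigma(M)$.

Given $K_X$ as in the statement, extend it by zero over $F_{2k}$. This gives a class $K$ as in Definition \ref{invariant}, with $\widehat K=K_X+K_M$. By Lemma \ref{necks}(iii) and Remark \ref{gluing},
$$I_\Sigma(K)=n_{\widehat K}(\Sigma^+,r(\Sigma^+))=SW_X(K_X)\pmod 2.$$

\smallskip
(iv) Let $h$ and $e$ be the usual generators for the summand $\CP\cs\CPb$. The classes $h+e$ and $h-e$ are represented by spheres of square zero in that summand, and these miss $\Sigma^+$ and $\Sigma^-$. For any characteristic $K$ the number $K\cdot h$ is odd, so $K$ pairs nontrivially with at least one of the two spheres. That sphere $S$ is $\widehat K$-violating, and
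\[
I_\Sigma(K)=n_{\widehat K}(\Sigma^+,S)+n_{\widehat K}(S,\Sigma^-)=0.\qedhere
\]
\end{proof}

Two classical facts let us move spheres into a prescribed class. By Wall \cite{Wall1}, the isometries of $H_2(Z)$ act transitively on the primitive, non-characteristic classes of any given square. By \cite{Wall2}, every such isometry is induced by a diffeomorphism, since $Z$ is the sum of $S^2\times S^2$ with an indefinite manifold. We also use that homologous spheres with simply-connected complements in a closed, simply-connected $4$-manifold are topologically isotopic \cite{Sunukjian}.

\smallskip
\noindent\emph{Proof of Theorem \ref{main1}.}
For $q\geq1$, let $E(2)_q$ be the simply-connected elliptic surface obtained from the $K3$ surface by a logarithmic transform of multiplicity $q$. It has $b^+=3$ and exactly $q$ basic classes, each of square zero and with invariant $\pm1$ \cite{FS}. Moreover $E(2)_q\cs\CP\cong4\CP\cs19\CPb$ by \cite{Moishezon}.

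Put $X_q=E(2)_q\cs\CPb$ and $p=\alpha^2$. By Remark \ref{facts}, $X_q\cs F_p$ is diffeomorphic to $Z$, and $\Sigma_p(X_q)$ represents a primitive, non-characteristic class of square $p$. By Wall's theorems, the diffeomorphism can be chosen to send this class to $\alpha$. We obtain topologically isotopic spheres $S_q\subset Z$ representing $\alpha$, all with simply-connected complements.

It suffices to find infinitely many $S_q$ no two of which are $k$-related. (By Remark \ref{facts}, allowing diffeomorphisms that reverse the orientation of the surface makes no difference.)

\smallskip
\noindent\bit{Case 1: $p=2k$.}
\smallskip

By the blow-up formula, $X_q$ has $2q$ classes as in Proposition \ref{prop}(iii). So $\N(S_q)$ is finite and at least $2q$. Pass to a subsequence along which these numbers are distinct. By Proposition \ref{prop}(ii), no two spheres in the subsequence are $k$-related.

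\smallskip
\noindent\bit{Case 2: $p=2k+1$.}
\smallskip

By Remark \ref{facts}, the blow-up of $(Z,S_q)$ is the standard sphere $\Sigma_{2k}(X_q\cs\CPb)$, whose invariant $\N$ is finite and at least $4q$. As in Case 1, there is a subsequence in which no two of the blow-ups are $k$-related. By Definition \ref{related}, the same is then true of the spheres $S_q$. \qed

\smallskip
\noindent\emph{Proof of Theorem \ref{main2}.}
Let $X^\circ$ be the middle level of $W$. It contains the ascending sphere $A$ of the $2$-handle and the attaching sphere $B$ of the $3$-handle. Orient them so that their classes satisfy $a\cdot b=1$. Both have trivial normal bundle, and surgery on them gives $X_0$ and $X_1$ respectively. Their complements are complements of circles in $X_0$ and $X_1$, and so are simply-connected.

We will construct one surface of genus $c(k+1)$ that is dual to a fiber on each side of the cobordism.

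\begin{enumerate}
\item Take a parallel copy of $B$. It meets $A$ in $c+1$ positive and $c$ negative points. Join $c$ pairs of opposite sign by disjoint arcs in $A$ that avoid $A\cap B$ and the remaining point, and tube the copy along these arcs. The result is a surface $T$ of genus $c$ in the class $b$, which is dual to $A$ and disjoint from $B$.

\item By Lemma \ref{norman}, there is a sphere $G$ in the class $b$ dual to $A$. After sliding it along $A$, we may assume that it coincides with $T$ near $A$. By Remark \ref{bulb}, an ambient isotopy fixing $A$ carries $G\cs cT^2$ to $T$. This isotopy carries a parallel copy of $G$ to a sphere $A^*$ in the class $b$ that is dual to $A$ and \emph{disjoint from $T$}. Perturb $A^*$ to be transverse to $B$ and to miss $A\cap B$. Lemma \ref{norman} also gives a sphere $B^*$ in the class $a$ dual to $B$.

\item Regular neighborhoods of $A\cup A^*$ and of $B^*\cup B$ are punctured copies of $S^2\times S^2$. They give splittings
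$$X_0\cs F_{2k}\ \cong\ X^\circ\ \cong\ X_1\cs F_{2k}.$$
In the first, $A^*$ is a fiber and $A$ is a constant section. In the second, $B$ is a fiber and $B^*$ is a constant section. The standard spheres $S_0=\Sigma_{2k}(X_0)$ and $S_1=\Sigma_{2k}(X_1)$ both represent $a+kb$. The first is dual to $A^*$, and the second is dual to $B$.

\item Since $b^2=0$, we may take $k$ disjoint parallel copies of $T$, close enough to $T$ that they miss $A^*\cup B$ and are each dual to $A$. Resolve their $k$ intersections with $A$. This gives a surface of genus $ck$ in the class $a+kb$. It meets $A^*$ only in the point $A\cap A^*$, and it meets $B$ only in the $2c+1$ points of $A\cap B$.

\item Join $c$ pairs of these points, of opposite sign, by disjoint arcs in $B$ that avoid the remaining point and the finite set $A^*\cap B$. Tubing along these arcs produces a surface $R$ of genus $c(k+1)$ in the class $a+kb$, which is dual to both $A^*$ and $B$.
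\end{enumerate}

The sphere $A^*$ has trivial normal bundle, and its complement is simply-connected because it has the dual sphere $A$. So Remark \ref{bulb}, applied with $A^*$, shows that $R$ is isotopic to $S_0\cs c(k+1)T^2$. Applied with $B$, it shows that $R$ is isotopic to $S_1\cs c(k+1)T^2$. \qed

\smallskip
\noindent\emph{Proof of Corollary \ref{exact}.}
The manifolds $X_0=K3\cs\CPb$ and $X_1=3\CP\cs20\CPb$ differ by a twist along Akbulut's cork \cite{Akbulut}. This twist is realized by an h-cobordism with one $2$-handle and one $3$-handle whose spheres meet in three points; see \cite[Section 9.3]{GS} and \cite{Ladu}. Its middle level is $X_1\cs S^2\times S^2\cong Z$.

Theorem \ref{main2}, with $c=1$, gives homologous standard spheres $S_0,S_1\subset Z$ of square $2k$ that are smoothly isotopic after $k+1$ stabilizations. They are topologically isotopic, and by Wall's theorems we may assume that they represent the given class. On the other hand, parts (iii) and (iv) of Proposition \ref{prop} give $\N(S_0)\geq2$ and $\N(S_1)=0$. By part (ii) the spheres are not $k$-related, so they are not equivalent after $k$ stabilizations. \qed

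\smallskip
\noindent\emph{Proof of Corollary \ref{double}.}
Singh \cite{Singh} proved that if two spheres are joined by a generic regular homotopy with at most $2m$ double points at each time, then they are joined by isotopies, $1$-handle additions and $1$-handle removals through surfaces of genus at most $m+1$. Theorem \ref{main1} forces $m+1\geq k+1$. \qed

\begin{remark*}
The ambient manifold in Theorem \ref{main1} is fixed, but the homology class depends on $k$. This is built into the method, since $\N(\Sigma)$ is defined only while the genus of $\Sigma$ is at most half its square. It is also why these invariants say nothing about stabilizations of the spheres of square $\pm1$ in \cite{AKMR}, or about surfaces in $S^4$. Reversing the orientation of $Z$ gives the same results for classes of square at most $-2$ in $21\CP\cs4\CPb$.
\end{remark*}

\noindent\bit{Question.} Fix a closed, simply-connected $4$-manifold and a homology class in it. Is there a bound on the number of stabilizations needed to make an exotic pair in that class equivalent?

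\end{document}
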